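\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{GammaI}{Gamma conjecture I at $\tau$}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\iu}{\mathrm i}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ch}{\operatorname{Ch}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Gamma conjecture I for rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hu, Ke, Li and Yang proved Conjecture $\cO$ and Gamma conjecture I for del Pezzo surfaces at the origin of the K\"ahler moduli space. We prove Gamma conjecture I for every smooth projective rational surface, Fano or not, at every real K\"ahler parameter in the domain of convergence. A nonnegative multiple of the point class may be added to the parameter. We also find the form of Conjecture $\cO$ that is valid in this generality, and show that no irrational surface satisfies the spectral hypothesis of Gamma conjecture I at such a parameter. The proof combines a Perron--Frobenius theorem for the light cone, the positivity of certain descendant invariants, and the Riemann--Roch formula.
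\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety. For Fano $X$, Galkin, Golyshev and Iritani \cite{GGI} formulated two linked conjectures on the quantum product $\star_\tau$ at $\tau=0$. Conjecture $\cO$ describes the eigenvalues of largest modulus of $c_1(X)\star_0$. Gamma conjecture I recovers the Gamma class of $X$ from the asymptotics of the quantum differential equation. Both statements make sense wherever the quantum product converges. In this paper we study them for all surfaces and all real K\"ahler parameters.

Assume from now on that $X$ is a surface. Write $c_1=c_1(X)$, and let $p$ be the point class. We call
\[
\tau=\delta+tp,\qquad \delta\in H^2(X,\bR),\quad t\geq0,
\]
a \emph{positive point} if the series defining $\star_{\delta'+tp}$ converge absolutely for all $\delta'$ near $\delta$. The case $t=0$ is that of small quantum cohomology. Every surface has positive points for every $t\ge 0$. For a del Pezzo surface, all points of $H^2(X,\bR)$ are positive.

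Let $U=(c_1-tp)\star_\tau$ be the multiplication by the Euler vector field on the even cohomology. \emph{Property $\cO$} asks that the spectral radius $\rho$ of $U$ be a simple eigenvalue, and that $u^k=\rho^k$ for every eigenvalue $u$ of modulus $\rho$, where $k$ is the divisibility of $c_1$. Our first result shows that on a rational surface only a negative real eigenvalue can violate this property.

\begin{thm}\label{thmO}
Let $X$ be a rational surface and $\tau$ a positive point. Then $U$ has a simple eigenvalue $T>0$ such that all the other eigenvalues lie in
\[
\{u\in\bC:|u|<T\}\cup(-\infty,-T].
\]
The only exception is $X=\bP^2$ with $t=0$, where the other eigenvalues are $Te^{\pm2\pi\iu/3}$. In all cases at most two eigenvalues, counted with multiplicity, are not real.
\end{thm}

The half-line cannot be removed. The blow-up of $\bP^2$ at $r$ points has positive points with $r$ eigenvalues less than $-T$ (see Section \ref{secbase}).

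Negative eigenvalues do not affect Gamma conjecture I. As noted in \cite[Remark 3.1.9]{GGI} and \cite{GHIKLS}, its formulation only needs \emph{condition} (SR): $U$ has a simple eigenvalue whose real part exceeds that of every other eigenvalue. The flat sections of the quantum connection with the fastest decay then form a line. This line determines a cohomology class up to a scalar, called the \emph{principal asymptotic class}. The Gamma class is $\hat\Gamma_X=\prod_i\Gamma(1+x_i)$, where the $x_i$ are the Chern roots of $TX$.

\begin{GammaI}
If {\upshape(SR)} holds at $\tau$, then the principal asymptotic class is $\hat\Gamma_X$.
\end{GammaI}

Our second result decides both the hypothesis and the conclusion. In it, $J_\tau(x)$ is Givental's $J$-function along the Euler flow through $\tau$.

\begin{thm}\label{thmGamma}
Let $X$ be a smooth projective surface and $\tau$ a positive point. Then {\upshape(SR)} holds at $\tau$ if and only if $X$ is rational. In that case the principal asymptotic class is $\hat\Gamma_X$, and there is $C_\tau>0$ with
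\[
\lim_{x\to+\infty}x\,e^{-Tx}J_\tau(x)=C_\tau\,\hat\Gamma_X .
\]
\end{thm}

\begin{cor}\label{cordP}
A del Pezzo surface satisfies {\upshape(SR)} and Gamma conjecture I at every $\tau\in H^2(X,\bR)$.
\end{cor}

At $\tau=0$, both conjectures were proved for del Pezzo surfaces by Hu, Ke, Li and Yang \cite{HKLY}. Other known cases include Grassmannians \cite{GGI}, Fano threefolds of Picard rank one \cite{GoZa} and flag varieties \cite{ChLi,Chow}. Galkin, Hu, Iritani, Ke, Li and Su \cite{GHIKLS} found counterexamples in higher dimension, and asked for the region of $H^2(X)$ on which the principal asymptotic class is $\hat\Gamma_X$. The closest work to ours is that of Hu, Ke, Li and Su \cite{HKLS}. They showed that for Fano manifolds this region is a union of components of the set where (SR) holds. For del Pezzo surfaces they verified (SR) along a particular path from $0$ towards the boundary of the moduli space, and deduced Gamma conjecture II.

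Theorem \ref{thmGamma} replaces that path by the whole real locus and removes the Fano hypothesis. Corollary \ref{cordP} does not extend to dimension three, since Gamma conjecture I fails for $\bP_{\bP^2}(\cO\oplus\cO(2))$ at some real parameters \cite[Section 7]{GHIKLS}. We do not treat parameters with $t<0$.

Perron--Frobenius theory was brought to this subject by Cheong and Li \cite{ChLi}, following a remark of Ono. In \cite{HKLY,HKLS} it is applied in carefully chosen bases. We use instead the light cone given by the Hodge index theorem, which works for all parameters at once and produces $T$. When $c_1^2<0$, the class $c_1$ lies outside this cone, and a second idea is needed to compare $T$ with the other eigenvalues. Each simple eigenvalue carries a $K$-class. Positivity of descendant invariants forces this class to have rank zero if $|u|>T$, whereas Riemann--Roch forbids rank zero if $u$ is not real. For the last step we need the $K$-classes to be integral. We check this near the blow-up limit, which was studied before in \cite{Bay,GySz,MiXi,HKLS}.

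Section 2 fixes notation and recalls the results that we use. Section 3 contains the positivity arguments. Theorem \ref{thmO} is proved in Section 4, and Theorem \ref{thmGamma} in Section 5.

\section{Preliminaries}

\subsection{Quantum cohomology and Gamma conjecture I for surfaces}

\subsubsection{Quantum cohomology}
Let $H^\bullet(X)=\bC\one\oplus H^2(X,\bC)\oplus\bC p$, with the bilinear Poincar\'e pairing $(\cdot,\cdot)$. We identify curve classes with divisor classes. The grading operator $\mu$ acts on the three summands by $-1,0,1$, and is skew-adjoint.

For an effective class $A\neq0$ with $n_A:=c_1\cdot A-1\ge0$, let $N_A$ be the genus zero Gromov--Witten invariant with $n_A$ point insertions. Put
\[
\cR=\{A:N_A\neq0\},\qquad f_A(t)=N_A\,t^{n_A}/n_A!,\qquad q^A=e^{\delta\cdot A}.
\]
At $\tau=\delta+tp$, and for $D,D'\in H^2(X,\bC)$, the quantum product is given by sums over $\cR$:
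\begin{equation}\label{product}
\begin{aligned}
D\star D'&=(D\cdot D')p+\textstyle\sum q^A(D\cdot A)(D'\cdot A)(f_AA+f_A'\one),\\
D\star p&=\textstyle\sum q^A(D\cdot A)(f'_AA+f_A''\one),\qquad
p\star p=\sum q^A(f''_AA+f_A'''\one).
\end{aligned}
\end{equation}
For $t\geq0$, let $\Omega_t\subset H^2(X,\bC)$ be the interior of the set of $\delta$ where these series converge absolutely. It is convex and invariant under imaginary translations. The positive points are those with $\delta\in\Omega_t$ real.

The operator $U$ is self-adjoint, and
\begin{equation}\label{U}
\begin{gathered}
U\one=c_1-tp,\qquad Up=\textstyle\sum q^A(2f'_AA+3f''_A\one),\\
UD=(c_1\cdot D)p+\textstyle\sum q^A(D\cdot A)(f_AA+2f_A'\one).
\end{gathered}
\end{equation}
Comparing with \eqref{product}, we get
\begin{equation}\label{dU}
\partial_DU=(D\star)+[(D\star),\mu].
\end{equation}

Let $v$ be a common eigenvector of all quantum multiplications. Since $(v,\alpha)=(\alpha\star v,\one)$ for all $\alpha$, we have $(v,\one)\neq0$. We always normalize $v=\beta\one+\gamma+p$ with $\gamma\in H^2(X,\bC)$. Then
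\begin{equation}\label{character}
D\star v=(D\cdot\gamma)v,\qquad p\star v=\beta v,\qquad Uv=(c_1\cdot\gamma-t\beta)v.
\end{equation}
If $u$ is a simple eigenvalue of $U$, its eigenvector is of this form, and \eqref{dU} gives $\partial_Du=D\cdot\gamma$.

\subsubsection{Gamma conjecture I}
We follow \cite[Section 2]{Iri09} and \cite[Section 2]{GGI}. The quantum connection is
\[
\nabla_\alpha=\partial_\alpha+z^{-1}(\alpha\star),\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}U+\mu.
\]
It has the fundamental solution $L(\tau,z)z^{-\mu}z^{c_1}$, where $L$ is the usual generating function of descendant invariants. When the product converges near the large radius limit, so does $L$, and flatness extends it to $\Omega_t$. It is entire in $z^{-1}$ and real for real $\tau,z$. Moreover $L=\mathrm{id}+O(z^{-1})$ and $L\one=\one-\tau/z+O(z^{-2})$.

Let $K(X)$ be the topological $K$-group and $\Ch=\sum_k(2\pi\iu)^k\mathrm{ch}_k$. The flat sections are
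\[
s_V(\tau,z)=\tfrac1{2\pi}L(\tau,z)z^{-\mu}z^{c_1}\big(\hat\Gamma_X\Ch(V)\big),\qquad V\in K(X)\otimes\bC.
\]
If $\chi$ is the Euler pairing and $D$ is an integral divisor class, then
\begin{equation}\label{pairing}
\big(s_V(\tau,e^{-\pi\iu}z),s_{V'}(\tau,z)\big)=\chi(V,V'),\qquad s_V(\tau+2\pi\iu D,z)=s_{V(-D)}(\tau,z).
\end{equation}
The Euler flow $(\delta,t)\mapsto(\delta+\sigma c_1,e^{-\sigma}t)$, $\sigma\in\bR$, acts by
\begin{equation}\label{flow}
U\mapsto e^\sigma e^{-\sigma\mu}Ue^{\sigma\mu},\qquad s_V(z)\mapsto e^{-\sigma\mu}s_V(e^{-\sigma}z).
\end{equation}

Suppose that (SR) holds, with rightmost eigenvalue $T$. Let $\mathcal A$ be the space of flat sections $s$ such that $e^{T/z}s$ has at most polynomial growth as $z\to+0$. Gamma conjecture I at $\tau$ is the statement $\mathcal A=\bC s_{\cO}$. The $J$-function is
\[
J_\tau(x)=z\,\big(L(\tau,z)z^{-\mu}z^{c_1}\big)^{-1}\one,\qquad x=1/z.
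\]

\subsubsection{The class of a simple eigenvalue}
Let $u$ be a simple eigenvalue of $U$, and $\psi$ an eigenvector with $(\psi,\psi)=1$. Consider the system
\begin{equation}\label{dual}
(U-\lambda)\,y'(\lambda)=\mu\,y(\lambda).
\end{equation}
At $u$ it has at most a simple pole, with residue $-\psi(\psi,\mu\,\cdot\,)$. The residue is nilpotent and kills $\psi$, because $(\psi,\mu\psi)=0$. So there is a unique holomorphic solution with $y(u)=\psi$, and it depends holomorphically on parameters.

Call $\phi\in\bR$ \emph{free} for $u$ if the ray $u+e^{\iu\phi}\bR_{>0}$ contains no eigenvalue. Along such a ray $y$ grows at most polynomially. Integration by parts shows that its Laplace transform is annihilated by $\nabla_{z\partial_z}$. Hence
\begin{equation}\label{laplace}
\frac1z\int_{u+e^{\iu\phi}\bR_{\geq0}}e^{-\lambda/z}y(\lambda)\,d\lambda=s_V(\tau,z),\qquad |\arg z-\phi|<\tfrac\pi2,
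\end{equation}
for a unique $V=V(u,\phi)\in K(X)\otimes\bC$. Like $\psi$, this class is defined up to sign. By \eqref{flow} it is invariant under the Euler flow. Turning the ray slightly, we obtain
\begin{equation}\label{asym}
e^{u/z}s_V\to\psi\quad\text{as } z\to0,\quad|\arg z-\phi|\leq\tfrac\pi2+\varepsilon,
\end{equation}
for some $\varepsilon>0$. If $U$ has simple spectrum, \eqref{asym} characterizes $s_V$ \cite[Section 2.5]{GGI}.

\begin{prop}\label{standard}
Assume that $K(X)$ is torsion free and that $U$ has simple spectrum at some point of $\Omega_t$.
\begin{enumerate}
\item For $V=V(u,\phi)$ we have $\chi(V,V)=1$. If $V'=V(u',\phi)$ and $\Im(e^{-\iu\phi}u)<\Im(e^{-\iu\phi}u')$, then $\chi(V,V')=0$.
\item The class $V(u,\phi)$ is constant when $(\delta,u,\phi)$ varies continuously with $u$ simple and $\phi$ free.
\item Suppose that at one point of $\Omega_t$ with simple spectrum, and for one $\phi$ free for all eigenvalues, all the $V(u,\phi)$ lie in $K(X)$. Then every class $V(u,\phi)$ over $\Omega_t$ lies in $K(X)$.
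\end{enumerate}
\end{prop}

\begin{proof}
For (1), insert \eqref{asym} into \eqref{pairing} with $\arg z=\phi+\pi/2$.

The points with simple spectrum form a connected dense open subset of $\Omega_t$. On it we use the following standard facts (\cite[Lecture 4]{Dub}, \cite[Sections 2.5, 2.6 and 4]{GGI}). The sections \eqref{laplace} are also flat in $\tau$. They form a basis when $\phi$ is free for all eigenvalues. Any two such bases are related by sign changes and by mutations $V\mapsto V-\chi(V,V')V'$ or $V\mapsto V-\chi(V',V)V'$. This proves (2) and (3) on the dense subset. They extend to the other points because \eqref{laplace} is holomorphic in $\delta$ and locally constant in $\phi$.
\end{proof}

\subsection{Rational surfaces}\label{secrat}
All the objects above are deformation invariant. So we may assume that a rational surface is either $\bP^1\times\bP^1$ or the blow-up $X_r$ of $\bP^2$ at $r\geq0$ very general points. On $X_r$, let $h$ be the line class and $E_1,\dots,E_r$ the exceptional classes.

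G\"ottsche and Pandharipande \cite[Sections 3 and 4]{GoPa} showed, for all $r$, that $N_A\geq0$ and that every $A\in\cR$ is the class of an irreducible rational curve. They also showed that $N_h=N_{h-E_j}=N_{E_j}=1$. The corresponding facts for $\bP^1\times\bP^1$ and its two rulings are classical. Adjunction gives $A^2\geq n_A-1$ for $A\in\cR$. Thus:
\begin{enumerate}
\item[(R1)] $N_A>0$ for $A\in\cR$. Either $A$ is nef, or $A$ is a $(-1)$-curve and $f_A'=0$.
\item[(R2)] Some $A\in\cR$ has $n_A\in\{1,2\}$. If $X\neq\bP^2$, the classes $A\in\cR$ with $n_A\leq1$ span $H^2(X,\bR)$.
\end{enumerate}

The big quantum cohomology of a smooth projective toric variety converges near the large radius limit \cite[Theorem 1.3]{Iri07}. Every rational surface is deformation equivalent to a toric one. On $X_r$, a class of $\cR$ other than the $E_j$ has the form $A=dh-\sum a_jE_j$ with $d\geq1$ and $0\leq a_j\leq d$. Convergence at one point with $t>0$ therefore gives a constant $C$ such that
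\begin{equation}\label{bound}
N_A/n_A!\leq C^d.
\end{equation}
In particular $\Omega_t\neq\emptyset$ for all $t\geq0$. The same holds for $\bP^1\times\bP^1$.

\section{Main technical results}

In this section $X$ is $\bP^1\times\bP^1$ or $X_r$, and $\omega$ is an ample integral class.

\subsection{A Perron--Frobenius theorem for the light cone}
Put
\[
\cL=\{D\in H^2(X,\bR):D^2\geq0,\ D\cdot\omega\geq0\},\qquad \cC=\bR_{\geq0}\one\oplus\cL\oplus\bR_{\geq0}\,p.
\]
By the Hodge index theorem both cones are self-dual. Moreover, if $D,D'\in\cL$ and $D\cdot D'=0$, then one of them is a nonnegative multiple of the other. Nef classes lie in $\cL$. So (R1) gives
\begin{equation}\label{nef}
f_A'(t)\,(D\cdot A)\geq0\qquad\text{for }D\in\cL,\ A\in\cR,\ t\geq0.
\end{equation}

We use a theorem of Schneider and Vidyasagar \cite{ScVi}. If a real operator $M$ satisfies $(Mv,v')\geq0$ for all $v,v'\in\cC$ with $(v,v')=0$, then $e^{sM}\cC\subset\cC$ for all $s\geq0$. In this case $(\lambda-M)^{-1}=\int_0^\infty e^{s(M-\lambda)}ds$ preserves $\cC$ for large $\lambda$. By Brouwer's theorem, $M$ then has an eigenvector in $\cC$.

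\begin{prop}\label{PF}
At a positive point, $M=\omega\star$ has an eigenvector $v_0=\beta_0\one+\gamma_0+p$ in the interior of $\cC$. Its eigenvalue $m$ is simple, and every eigenvector of $M$ in $\cC$ is a multiple of $v_0$.
\end{prop}

\begin{proof}
Let $v=a\one+D+bp$ and $v'=a'\one+D'+b'p$ lie in $\cC$. Then $(Mv,v')$ equals
\[
\omega\cdot(aD'+a'D)+\sum q^A(\omega\cdot A)\Big(f_A\,(D\cdot A)(D'\cdot A)+f_A'\,(bD'+b'D)\cdot A+f''_A\,bb'\Big).
\]
If $(v,v')=0$, then $D\cdot D'=0$, and so $(D\cdot A)(D'\cdot A)\geq0$ for every $A$. With \eqref{nef}, all terms are nonnegative. Hence $M$ has an eigenvector in $\cC$.

Let $v=a\one+D+bp\in\cC$ be any such eigenvector, with eigenvalue $m$. Then $mb=\omega\cdot D$ and
\begin{align}
mD&=a\omega+\textstyle\sum q^A(\omega\cdot A)\big(f_A\,(D\cdot A)+bf'_A\big)A,\label{eig1}\\
ma&=\textstyle\sum q^A(\omega\cdot A)\big(f'_A\,(D\cdot A)+bf''_A\big).\label{eig2}
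\end{align}
Suppose $D=0$. Pairing \eqref{eig1} with $\omega$ gives $a=0$ and $bf_A'=0$ for all $A$. Then \eqref{eig2} gives $bf_A''=0$, so $b=0$ by (R2). This is absurd. Hence $D\neq0$, and $m,b>0$.

Suppose $D^2=0$, so that $X\neq\bP^2$. Pairing \eqref{eig1} with $D$ gives a vanishing sum of nonnegative terms. So $D\cdot A=0$ for all $A\in\cR$ with $n_A\leq1$, contrary to (R2). Hence $D^2>0$, and $a>0$ by \eqref{eig2} and (R2).

Thus $M$ has no eigenvector on the boundary of $\cC$. The eigenspace of $v$ is therefore a line, since otherwise it would meet the boundary outside $0$. As $M$ is self-adjoint and $(v,v)>0$, the eigenvalue is simple. Uniqueness follows because two interior vectors of $\cC$ are never orthogonal.
\end{proof}

It follows that $v_0$ is a common eigenvector of all quantum multiplications, and that it is a smooth function of real $\delta\in\Omega_t$. Define the real number $T=T(\tau)$ by $Uv_0=Tv_0$.

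\begin{prop}\label{simple}
At every positive point, $T$ is a simple eigenvalue of $U$.
\end{prop}

\begin{proof}
Suppose not. The complement $v_0^\perp$ is invariant under the commuting quantum multiplications. So it contains a common eigenvector $v=\beta\one+\gamma+p$ with $Uv=Tv$. Write $Mv=m'v$, where $m'\neq m$ by Proposition \ref{PF}. Differentiate $Uv_0=Tv_0$ in the direction $\omega$ and pair with $v$. By \eqref{dU},
\[
0=(v,[M,\mu]v_0)=(m'-m)(v,\mu v_0)=(m'-m)(\beta-\beta_0).
\]
Hence $\beta=\beta_0$, and $D:=\Re(v_0-v)$ lies in $H^2(X,\bR)$. By \eqref{character} it satisfies
\[
UD=TD,\qquad p\star D=\beta_0D,\qquad D\cdot\gamma_0=(v_0,v_0)>0.
\]
The second equation gives $\beta_0D^2=\sum q^Af_A'\,(D\cdot A)^2\geq0$. With the third, this shows $D\in\cL$. The $\one$-component of the first equation reads $\sum q^Af_A'\,(D\cdot A)=0$. By \eqref{nef} every term vanishes. Then the $H^2$-component of $p\star D$ is zero, so $\beta_0D=0$. This is a contradiction.
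\end{proof}

\subsection{Positivity of descendant invariants}
Consider $P=L(\tau,-1/w)p=\sum_{n\geq0}P_nw^n$. As a formal series, $P=p+\sum_{A\neq0}q^AP^A$. Here $A$ runs over effective classes, and $P^A$ is a polynomial in $t,w$ by the dimension constraint. The flatness of $z^{-1}Lp$ means that
\begin{equation}\label{Prec}
\partial_\alpha P=w\,\alpha\star P,\qquad (n+1-\mu)P_n=UP_{n-1},\qquad P_0=p.
\end{equation}

\begin{lemma}\label{positive}
The coefficient of every monomial $q^At^kw^n$ in $P$ lies in $\cC$.
\end{lemma}

\begin{proof}
For $\bP^2$, the first equation of \eqref{Prec} expresses $(d-wh\cup)P^{dh}$ through terms of lower degree, with nonnegative coefficients in the basis $\one,h,p$. The inverse of $d-wh\cup$ also has nonnegative coefficients. So the claim follows by induction on $d$.

Let $X\neq\bP^2$, and write $G=(P,\one)=\sum_Aq^Ag_A$, with $g_0=1$. From $\partial_\alpha G=w(P,\alpha)$ we get
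\[
wP^A=(\partial_tg_A)\one+g_AA+wg_A\,p.
\]
It therefore suffices to show that $g_A\in\bR_{\geq0}[t,w]$, and that $g_A=0$ unless $A$ is nef. We use induction on $\omega\cdot A$.

Real isotropic classes span $H^2(X,\bR)$. So for $A\neq0$ we can choose a real $D$ with $D^2=0$ and $D\cdot A\neq0$. The coefficient of $q^A$ in $\partial_D^2G=w^2(P,D\star D)$ is
\[
(D\cdot A)^2g_A=\sum_{B\in\cR}(D\cdot B)^2\Big(wf_B\;B\cdot(A-B)+w^2f_B'\Big)g_{A-B}.
\]
By induction every summand has nonnegative coefficients, and hence so does $g_A$. If $g_A\neq0$, some summand is nonzero, and then $A-B$ is nef. If $B$ is nef, so is $A$. Otherwise $B$ is a $(-1)$-curve and $f_B'=0$, so $B\cdot(A-B)\geq1$. Then $A\cdot B\geq0$. Since $A=B+(A-B)$ is nonnegative on every other irreducible curve, $A$ is nef.
\end{proof}

\begin{prop}\label{growth}
We have $T>0$. For every $\delta\in\Omega_t$, the series
\[
\hat P(\lambda)=\sum_{n\geq0}n!\,P_n\lambda^{-n-1}
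\]
converges for $|\lambda|>T(\Re\tau)$ and solves \eqref{dual} there.
\end{prop}

\begin{proof}
By \eqref{Prec}, $P_n$ is a polynomial in the entries of $U$. So its expansion in the $q^A$ converges absolutely on $\Omega_t$.

At a positive point $P_n\in\cC$, by Lemma \ref{positive}. Since $(1-\mu)\cC\subset\cC$,
\[
n(P_n,v_0)\leq\big((n+1-\mu)P_n,v_0\big)=T(P_{n-1},v_0).
\]
By (R2) we have $Up\neq0$, hence $P_1\neq0$. The case $n=1$ then gives $T>0$. Iterating, $n!\,(P_n,v_0)\leq\beta_0T^n$.

Now let $\delta$ be complex, and take $v_0$ at $\Re\tau$. There is a constant $c$ with $\|v\|\leq c\,(v,v_0)$ for all $v\in\cC$. Applying this to each term of $P_n$ gives
\[
\|P_n(\tau)\|\leq c\,(P_n(\Re\tau),v_0)\leq c\,\beta_0\,T(\Re\tau)^n/n!.
\]
This proves the convergence. Equation \eqref{dual} for $\hat P$ is the recursion in \eqref{Prec}.
\end{proof}

\subsection{The rank of the class of an eigenvalue}

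\begin{lemma}\label{infinity}
Let $V$ and $y=y_0\one+y_1+y_2p$ be as in \eqref{laplace}, with $y_1\in H^2(X,\bC)$. Put $a=\rk V/2\pi$ and $b=\iu\,c_1(V)$. As $\lambda\to\infty$ along the ray,
\[
y_0=a\lambda+O(1),\qquad y_1=a(c_1\log\lambda-\delta)+b+o(1),\qquad y_2=O(1).
\]
\end{lemma}

\begin{proof}
For later use we write $U=W-Q$, where $Q$ kills $\one$ and $p$ and preserves $H^2(X,\bC)$. We assume that $R=(\lambda+Q)^{-1}$ has norm at most $1/|\lambda|$ on the ray. For the lemma itself, take $Q=0$.

Work on a tail of the ray on which $|\lambda|$ increases and exceeds $2\|W\|$. Put $\xi=y_0/\lambda$, $\eta=y_2/\lambda$ and $\nu=|\xi|+|\eta|$. We have $(\lambda-U)^{-1}=R+RWR+O(|\lambda|^{-3})$, so \eqref{dual} becomes
\[
y'=(1+RW)(\xi\one-\eta p)+O(\nu|\lambda|^{-2}).
\]
In particular $\xi'=O(\nu|\lambda|^{-2})$ and $\eta'=-2\eta/\lambda+O(\nu|\lambda|^{-2})$. The term $-2\eta/\lambda$ decreases $|\eta|$, so $\nu$ is bounded by Gronwall's inequality. Hence $\xi$ has a limit $a'$, and $(\lambda^2\eta)'=O(1)$. Using $W\one=c_1-tp$, we obtain
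\begin{equation}\label{uniform}
y_0/\lambda=a'+O(|\lambda|^{-1}),\qquad y_2=O(1),\qquad y_1'=a'Rc_1+O(|\lambda|^{-2}).
\end{equation}
The choice of tail and the implied constants depend only on bounds for $|u|$, for $\|W\|$, and for $y$ at the start of the tail.

For $Q=0$ we get $y_1=a'(c_1\log\lambda-\delta)+b'+o(1)$ for some $b'$. Let $z\to\infty$ with $\arg z=\phi$. The $H^0$- and $H^2$-components of the left side of \eqref{laplace} are
\[
a'z+O(1)\qquad\text{and}\qquad a'\big((\log z-C_{\rm eu})c_1-\delta\big)+b'+o(1),
\]
where $C_{\rm eu}$ is Euler's constant. We have $\hat\Gamma_X=\one-C_{\rm eu}c_1+\cdots$ and $L\one=\one-\tau/z+O(z^{-2})$. So the components of the right side have the same form, with $a,b$ in place of $a',b'$. Hence $a'=a$ and $b'=b$.
\end{proof}

The next statement is related to \cite[Proposition 3.7.6]{GGI}, which links the principal asymptotic class with the radius of convergence of the regularized quantum period.

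\begin{prop}\label{rankzero}
Let $\delta\in\Omega_t$, and let $u=|u|e^{\iu\phi}$ be a simple eigenvalue for which $\phi$ is free. If $|u|>T(\Re\tau)$, then $V(u,\phi)$ has rank zero.
\end{prop}

\begin{proof}
By Proposition \ref{growth}, both $y$ and $\hat P$ solve \eqref{dual} on the closed ray. Since $U$ is self-adjoint and $\mu$ is skew-adjoint, $(y,\mu\hat P)$ is constant. Its value at $u$ is $(\psi,(U-u)\hat P'(u))=0$. At infinity $\mu\hat P=p/\lambda+O(\lambda^{-2})$, so its limit is $\rk V/2\pi$ by Lemma \ref{infinity}.
\end{proof}

\section{Conjecture $\cO$ for rational surfaces}

\subsection{Proof of Theorem \ref{thmO}}\label{secO}
We first deduce the theorem from the following proposition. For del Pezzo surfaces with $t=0$ it is essentially contained in \cite{HKLS}.

\begin{prop}\label{base}
For every $t\geq0$ there is a real $\delta_*\in\Omega_t$ at which the following hold.
\begin{enumerate}
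\item $U$ has simple spectrum. It has a unique rightmost eigenvalue $u_0$, which is positive, and $V(u_0,0)=\pm\cO$.
\item The phase $\pi/12$ is free for every eigenvalue $u$, and $V(u,\pi/12)\in K(X)$.
\end{enumerate}
\end{prop}

By Proposition \ref{standard}(3), every class $V(u,\phi)$ over $\Omega_t$ then lies in $K(X)$. Let $\tau$ be a positive point.

\smallskip
\emph{Step 1: at most two eigenvalues are not real.}
The Hermitian form $(v,\bar v')$ has signature $(2,b_2(X))$ on $H^\bullet(X)$, hence $(1,b_2(X))$ on $v_0^\perp$. The sum of the generalized eigenspaces with $\Im u>0$ is an isotropic subspace of $v_0^\perp$, because $U$ is real and self-adjoint. So it has dimension at most one.

\smallskip
\emph{Step 2: an eigenvalue with $\Im u>0$ satisfies $|u|\leq T$.}
By Step 1, $u$ is simple and every $\phi\in[0,\pi]$ is free for $u$. Hence $V:=V(u,0)=V(u,\arg u)$. As $V\in K(X)$, the complex conjugate of $\Ch(V)$ is $\Ch(V^\vee)$. Conjugating \eqref{laplace} therefore gives $V(\bar u,0)=\pm V^\vee$. By Proposition \ref{standard}(1),
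\[
\chi(V,V)=1,\qquad\chi(V^\vee,V)=0.
\]
If $V$ had rank zero, Riemann--Roch would give $\chi(V,V)=-c_1(V)^2$ and $\chi(V^\vee,V)=c_1(V)^2$. This is impossible, so $\rk V\neq0$.

For complex $\delta'$ near $\delta$, the radial ray from $u(\delta')$ is still free, and its class is still $V$. Proposition \ref{rankzero} gives
\begin{equation}\label{dominate}
|u(\delta')|\leq T(\Re\delta'+tp).
\end{equation}

\smallskip
\emph{Step 3: equality occurs only for $\bP^2$ with $t=0$.}
Suppose $u=\zeta T$ with $|\zeta|=1$ and $\Im\zeta>0$. Let $v=\beta\one+\gamma+p$ be its eigenvector. Equality holds in \eqref{dominate} at $\delta'=\delta$, so the logarithms of both sides have the same differential there. This says that $\Re(D\cdot\gamma/u)=\Re(D\cdot\gamma_0/T)$ for all complex $D$. Hence $\gamma=\zeta\gamma_0$.

If $X\neq\bP^2$, choose a real $D\neq0$ with $D^2=0$. Then $D\star D=D'+c\one$ with $D'\in H^2(X,\bR)$ and $c\in\bR$. By \eqref{character}, the real polynomial
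\[
(D\cdot\gamma_0)^2x^2-(D'\cdot\gamma_0)x-c
\]
vanishes at $1$ and $\zeta$, hence also at $\bar\zeta$. But $D\cdot\gamma_0\neq0$, since $\gamma_0^2>0$. This is a contradiction.

If $t>0$, then \eqref{character} gives $\beta=\zeta\beta_0$. So $0=(v,v_0)=\zeta(\gamma_0^2+\beta_0)+\beta_0$, which forces $\zeta$ to be real. This is again a contradiction.

For $\bP^2$ with $t=0$, the characteristic polynomial is $\lambda^3-27q^h$.

\smallskip
\emph{Step 4: no real eigenvalue exceeds $T$.}
By Proposition \ref{simple} and Step 2, $T$ is simple and no other eigenvalue has real part $T$. So the number of eigenvalues with real part greater than $T$ is constant on the convex set $\Omega_t\cap H^2(X,\bR)$. At $\delta_*$ the class $V(u_0,0)$ has nonzero rank, so $u_0\leq T$ by Proposition \ref{rankzero}. Hence $T=u_0$ at $\delta_*$, and the number is zero. This proves Theorem \ref{thmO}.\qed

\subsection{Proof of Proposition \ref{base}}\label{secbase}
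We use the Gamma conjectures for projective spaces \cite[Theorem 5.0.1]{GGI}. For $\bP^2$ at $\tau=0$ they give $V(3,0)=\pm\cO$. For $\bP^1$ at a real parameter, they say that the two flat sections with the asymptotics \eqref{asym} come from $K(\bP^1)$, and that for small $\phi$ the positive eigenvalue corresponds to $\pm\cO$.

\subsubsection{The case $\bP^1\times\bP^1$}
Choose a real $\delta$ near the large radius limit at which the two rulings have parameters $q_1\neq q_2$. At $t=0$ the eigenvalues $\pm2\sqrt{q_1}\pm2\sqrt{q_2}$ are distinct. The connection and the sections $s_V$ are tensor products of those of the two factors. Since \eqref{asym} characterizes the sections, (1) and (2) hold. They persist for small $t>0$ by continuity and flatness. The Euler flow then gives every $t>0$.

\subsubsection{The case $X_r$}
The limit that we use is that of \cite{Bay,GySz}. For the classes supported on the exceptional curves, compare \cite{MiXi}. For the use of monodromy in Step 2, compare \cite{GGI,HKLS}.

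For $|\theta|\leq2\pi$ and small $\epsilon>0$, put
\[
\tau_{\epsilon,\theta}=(3\log\epsilon+\iu\theta)h-\sum_j(\log j)E_j+tp.
\]
Thus $q^h=\epsilon^3e^{\iu\theta}$ and $q^{E_j}=j$. By \eqref{bound}, its $H^2$-component lies in $\Omega_t$. We show that $\tau_{\epsilon,0}$ is the required point. The Euler flow carries $\tau_{\epsilon,\theta}$ to
\[
\tilde\tau_{\epsilon,\theta}=\iu\theta h-\sum_j\log(j/\epsilon)E_j+\epsilon tp,
\]
and we may work at either point.

Decompose $H^\bullet(X)=H'\oplus H''$, with $H'=\langle\one,h,p\rangle$ and $H''=\langle E_1,\dots,E_r\rangle$. We use the norm for which these vectors are orthonormal. At $\tilde\tau_{\epsilon,\theta}$, for $d=h\cdot A\geq1$, the quantity $q^Af_A^{(k)}$ is $\epsilon^{3d-1-k}$ times a number independent of $\epsilon$. By \eqref{U} and \eqref{bound}, we can therefore write
\[
U=W-Q,\qquad Q|_{H'}=0,\qquad QE_j=(j/\epsilon)E_j,
\]
where $W$ is holomorphic at $\epsilon=0$. At $\epsilon=0$, the $H'$-block of $W$ is the operator $U_{\bP^2}$ with $q^h=e^{\iu\theta}$.

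Multiply the $H''$-rows of $\lambda-U$ by $\epsilon$. The resulting matrix is holomorphic at $\epsilon=0$. There it is block triangular, with diagonal blocks $\lambda-U_{\bP^2}$ and $\mathrm{diag}(1,\dots,r)$. Hence $U$ has three simple eigenvalues
\[
u_k=3e^{\iu(\theta+2\pi k)/3}+O(\epsilon),\qquad k=-1,0,1.
\]
Away from them, $(\lambda-U)^{-1}$ extends holomorphically to $\epsilon=0$, with value $(\lambda-U_{\bP^2})^{-1}\oplus0$. Considering $\epsilon U$, we see that the remaining eigenvalues are $u_j'=-j/\epsilon+O(1)$, for $1\leq j\leq r$.

For $\theta=0$ and small $\epsilon$, it follows that the spectrum is simple and that $u_0$ is real, positive and rightmost. The phase $\pi/12$ is free for all eigenvalues, and every phase in $[0,\pi/12]$ is free for the $u_k$. By Proposition \ref{standard}(2), the corresponding classes do not depend on $\epsilon$. We now compute them.

\smallskip
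\emph{Step 1: $V(u_0,0)=\pm\cO$.}
Work at $\tilde\tau_{\epsilon,0}$, and let $y,a,b$ be as in Lemma \ref{infinity}. The resolvent extends holomorphically to $\epsilon=0$, and so do its residue at $u_0$ and the vector $\psi$. Hence $y$ converges, locally uniformly on $(3,\infty)$, to the solution $y^*$ for the eigenvalue $3$ of $\bP^2$.

The norm $\|W\|$ is bounded, and $R=(\lambda+Q)^{-1}$ has norm at most $1/\lambda$ for $\lambda>0$. So \eqref{uniform} holds uniformly in $\epsilon$. The function
\[
\ell_\epsilon(\lambda)=3h\log\lambda-\sum_jE_j\log(1+\epsilon\lambda/j)
\]
has derivative $Rc_1$. For fixed $\epsilon$ it equals $c_1\log\lambda-\delta+o(1)$ as $\lambda\to\infty$, where $\delta$ is the $H^2$-component of $\tilde\tau_{\epsilon,0}$. Lemma \ref{infinity} and \eqref{uniform} thus give, uniformly in $\epsilon$,
\[
y_0/\lambda=a+O(\lambda^{-1}),\qquad y_1=a\,\ell_\epsilon(\lambda)+b+O(\lambda^{-1}).
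\]
Let $\epsilon\to0$ with $\lambda$ fixed. We get $y_0^*/\lambda=a+O(\lambda^{-1})$ and $y_1^*=3ah\log\lambda+b+O(\lambda^{-1})$. Lemma \ref{infinity} for $\bP^2$ now yields $2\pi a=\pm1$ and $b=0$. So $V=V(u_0,0)$ equals $\pm\cO+c\,\cO_{pt}$ for some $c\in\bC$. Finally $1=\chi(V,V)=1\pm2c$, so $c=0$.

\smallskip
\emph{Step 2: $V(u_{\pm1},0)$ is $\cO(\mp h)$ up to sign.}
For $|\theta|\leq2\pi$, the horizontal ray from $3e^{\iu\theta/3}$ misses the other two cube roots of $27e^{\iu\theta}$. So for small $\epsilon$ the phase $0$ stays free for $u_0$, and its class stays $\pm\cO$. At $\theta=\pm2\pi$ the operator $U$ is the same as at $\theta=0$, and $u_0$ has moved to $u_{\pm1}$. The claim follows from the second identity in \eqref{pairing}.

\smallskip
\emph{Step 3: $V(u'_j,\pi/12)=\pm\cO_{E_j}(-1)$.}
Work at $\tau_{\epsilon,0}$. As $\epsilon\to0$, the operator $U$ converges to
\[
\one\mapsto c_1-tp,\qquad h\mapsto3p,\qquad E_j\mapsto p-jE_j,\qquad p\mapsto0.
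\]
For this operator and its simple eigenvalue $-j$, the normalized holomorphic solution of \eqref{dual} is $\pm\iu(E_j+p/\lambda)$. The estimates \eqref{uniform}, with $Q=0$, hold uniformly in $\epsilon$. Letting $\epsilon\to0$ in the first one gives $a=0$. The third then gives $y_1=b+O(|\lambda|^{-1})$ uniformly, so $b=\pm\iu E_j$.

Thus $V=V(u_j',\pi/12)$ has rank zero and $c_1(V)=\pm E_j$. By Step 1 and Proposition \ref{standard}(1), we also have $\chi(\cO,V)=0$. These conditions give $V=\pm\cO_{E_j}(-1)$, which completes the proof of Proposition \ref{base}.\qed

\smallskip
At $\tilde\tau_{\epsilon,0}$ the $r$ eigenvalues $u_j'$ are real and less than $-u_0=-T$. This is the example announced after Theorem \ref{thmO}.

\section{Gamma conjecture I for surfaces}

\subsection{Rational surfaces}
Let $X$ be rational and $\tau$ a positive point. By Theorem \ref{thmO}, condition (SR) holds. In particular, $T$ is simple and the phase $0$ is free for it on the whole convex set $\Omega_t\cap H^2(X,\bR)$. We saw in Section \ref{secO} that $T=u_0$ at $\delta_*$. So Propositions \ref{standard}(2) and \ref{base} give $V(T,0)=\pm\cO$ at $\tau$. (For Fano manifolds, this propagation is the global Gamma-I theorem of \cite{HKLS}.) With $\psi=v_0/\sqrt{(v_0,v_0)}$, we thus have
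\begin{equation}\label{sO}
e^{T/z}s_\cO(\tau,z)\to\pm\psi\qquad\text{as }z\to+0.
\end{equation}

The remaining argument is that of \cite[Sections 3.3--3.6]{GGI}. We include it because $X$ need not be Fano.

\begin{lemma}\label{ODE}
Consider the equations $\eta'=\big(\pm(U-T)+\mu/x\big)\eta$ as $x\to+\infty$. For the sign $-$, the solutions of at most polynomial growth form a space of dimension at most one. For the sign $+$, every solution converges to a multiple of $\psi$.
\end{lemma}

\begin{proof}
On $\psi^\perp$ the spectrum of $U-T$ lies in the open left half-plane. Choose a Hermitian inner product on $\psi^\perp$ and $\kappa>0$ with $\Re\langle(U-T)\xi,\xi\rangle\leq-2\kappa|\xi|^2$. Write $\eta=c\psi+\xi$ with $\xi\in\psi^\perp$. Then
\[
c'=-(\xi,\mu\psi)/x,\qquad \xi'=\pm(U-T)\xi+O\big((|c|+|\xi|)/x\big).
\]

Take the sign $-$, and let $x\geq x_0\gg0$. The region $|\xi|\geq|c|$ is forward invariant, and $|\xi|'\geq\kappa|\xi|$ in it. So a solution of at most polynomial growth with $c(x_0)=0$ vanishes.

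Take the sign $+$. Since $\mu\psi\in\psi^\perp$, there is $\xi_0\in\psi^\perp$ with $(U-T)\xi_0=\mu\psi$. Put $\tilde c=c+(\xi,\xi_0)/x$. For large $x$,
\[
\tilde c\,'=O\big((|\tilde c|+|\xi|)/x^2\big),\qquad (|\xi|^2)'\leq-2\kappa|\xi|^2+O(|\tilde c|^2/x^2).
\]
By Gronwall's inequality, $|\tilde c|^2+|\xi|^2$ is bounded. Hence $\tilde c$ converges and $\xi\to0$.
\end{proof}

For a flat section $s$, the function $e^{Tx}s(1/x)$ solves the equation with the sign $-$. By \eqref{sO} we conclude that $\mathcal A=\bC s_\cO$. This is Gamma conjecture I at $\tau$.

Next let $Y=Lz^{-\mu}z^{c_1}$, with $z=1/x$, and let $\ell$ be a linear form on $H^\bullet(X)$. Define $\eta(x)$ by $(\eta,\alpha)=e^{-Tx}\ell(Y^{-1}\alpha)$ for all $\alpha$. Then $\eta$ solves the equation with the sign $+$, so it tends to some $c\psi$. By \eqref{sO},
\[
\ell(\hat\Gamma_X)=2\pi\,(\eta,e^{Tx}s_\cO)=\pm2\pi c,\qquad \ell\big(xe^{-Tx}J_\tau(x)\big)=(\eta,\one)\to\frac{c}{\sqrt{(v_0,v_0)}}.
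\]
The sign does not depend on $\ell$. The $H^0$-component of $J_\tau(x)$ is $(P,\one)$ evaluated at $w=x$, which is positive by Lemma \ref{positive}. So the sign is $+$, and
\[
\lim_{x\to+\infty}xe^{-Tx}J_\tau(x)=\frac{\hat\Gamma_X}{2\pi\sqrt{(v_0,v_0)}}.
\]

\subsection{Irrational surfaces}
Let $X$ be irrational. After a deformation, $X$ is the blow-up of a minimal surface $S$ at very general points, with exceptional curves $E_j$. Either $K_S$ is nef, or $S$ is a $\bP^1$-bundle over a curve of positive genus. In both cases we will see that $\cR$ is finite, so that $\Omega_t=H^2(X,\bC)$.

\subsubsection{The case where $K_S$ is nef}
No rational curve passes through a very general point of $S$. So a genus zero stable map with $c_1\cdot A\geq1$ covers some $E_j$, and it misses a general point of $X$. Hence $\cR$ consists of the $E_j$. By \eqref{U}, the operator $U$ preserves the flag $\bC p\subset H^2(X,\bC)\oplus\bC p\subset H^\bullet(X)$. Its eigenvalues are the numbers $-q^{E_j}<0$, together with $0$ of multiplicity $b_2(S)+2$. So (SR) fails.

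\subsubsection{The ruled case}
Let $F$ be the fibre class. Every genus zero stable map lands in a fibre, so it meets at most one of several general points. Hence $\cR$ consists of $F$, the $E_j$ and the $F-E_j$, each with $N_A=1$.

The isotropic plane $I=\langle F,p\rangle$ is invariant, with $UF=2p$ and $Up=2q^FF$. Its eigenvalues are $\pm2\sqrt{q^F}$. The dual space $H^\bullet(X)/I^\perp$ has the same eigenvalues. On $I^\perp/I$, the $E_j$ form a basis of eigenvectors, with eigenvalues $-q^{E_j}-q^{F-E_j}$. So the rightmost eigenvalue $2\sqrt{q^F}$ is double, and (SR) fails.

This completes the proof of Theorem \ref{thmGamma}. For a del Pezzo surface the sums \eqref{product} are finite at $t=0$, which gives Corollary \ref{cordP}.\qed

\end{document}
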